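\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bP}{\mathbb P}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\gr}{gr}

\title[Subfields of the function field of a hypersurface]
{On subfields of the function field of a very general hypersurface of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

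\begin{document}

\begin{abstract}
We study dominant rational maps from a very general hypersurface $X\subset\bP^{n+1}$ of degree $d\ge n+3$. Using deformation theory and reduction modulo $p$, we prove that such a map is birational or has a rationally connected target, except possibly for finitely many pairs $(n,d)$. In particular the statement holds for every $d\ge n+3$ when $n$ is large. This extends to all dimensions a theorem of Lee and Pirola on surfaces in $\bP^3$.
\end{abstract}
\maketitle

A very general plane curve of degree at least four has a simple Jacobian, so it covers no curve of positive genus other than itself. One expects very general hypersurfaces of general type to behave similarly in every dimension. Guerra and Pirola \cite{GP} showed that a very general surface in $\bP^3$ of degree $5\le d\le 11$ dominates no other surface of general type. Lee and Pirola \cite{LP} settled the case of surfaces: for every $d\ge5$, a dominant rational map to a non-rational surface is birational. Complete intersection surfaces are considered in \cite{CCR}. In dimension at least three, Lee, Luo and Zhang \cite{LLZ} proved that the target of a surjective \emph{morphism} of sufficiently large degree is a klt Fano variety, and they left the case of rational maps open.

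Our main result treats rational maps in every dimension, with no assumption on the target or on the degree of the map.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ with the following property. Let $n\ge2$, and let $X\subset\bP^{n+1}$ be a very general complex hypersurface of degree $d\ge\max(n+3,d_0)$. If $f\colon X\dashrightarrow Y$ is a dominant rational map to a smooth projective variety, then $f$ is birational or $Y$ is rationally connected.
\end{theorem}

The constant $d_0$ does not depend on $n$. So the theorem covers the whole general type range $d\ge n+3$ apart from finitely many pairs $(n,d)$, and it covers every such degree when $n\ge d_0$. It is enough that the coefficients of the equation of $X$ be algebraically independent over $\bQ$. In terms of fields the result reads as follows.

\begin{theorem}\label{fields}
Let $X$ be as in Theorem~\ref{main}. Every field $K'$ with $\bC\subset K'\subsetneq\bC(X)$ is the function field of a rationally connected variety.
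\end{theorem}

Rationally connected curves and surfaces are rational, so for $n=2$ this is the conclusion of \cite{LP}. For $n\ge3$ one cannot ask for rationality, since $X$ dominates $\bP^n$ and hence every unirational variety of dimension at most $n$.

We deduce both theorems from the case of generically finite maps.

\begin{theorem}\label{finite}
There are only finitely many pairs $(n,d)$, with $n\ge2$ and $d\ge n+3$, for which a very general hypersurface of degree $d$ in $\bP^{n+1}$ has a dominant rational map of finite degree $\ge2$ to a non-uniruled variety.
\end{theorem}

The proof in \cite{LP} rests on the classification of surfaces, and we need a different method. Resolve $f$ by a morphism $g\colon Z\to Y$. The sections of $K_Z+g^*K_Y$ are the bicanonical forms on $X$ that lie in a certain ideal $I$. Since $f$ deforms with $X$, those of trace zero lie in the Jacobian ideal, and this bounds $I$ from above in low degrees. For a bound from below we reduce modulo a large prime $p$. If $Y$ is not uniruled, the Frobenius power $I^{[p]}$ contains elements $F^{p-1}Q$, where $F$ is the equation of $X$ and $Q$ has controlled degree. It also contains their derivatives with respect to the coefficients of $F$. The main point, Proposition~\ref{key}, is that many linear combinations of these derivatives are divisible by a high power of a linear form. After dividing, we find more elements of low degree in $I$ than the upper bound allows.

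Several ingredients are well known. The use of Hodge theory and of the trace in Lemma~\ref{degree} follows \cite{GP,BCD,LLZ}. The vector fields \eqref{xi} come from the work of Ein and Voisin on subvarieties of hypersurfaces \cite{Ein,V1}, and differentiation in the direction of the parameters is used in \cite{EKL}. The stability of Frobenius powers under derivations and the Cartier operator argument of Lemma~\ref{seed} are standard in the theory of test ideals \cite{BMS,HY}. Hilbert functions of Frobenius powers are applied to interpolation problems in \cite{DH}.

Our estimates are effective, but the resulting $d_0$ is very large and we have not computed it. We expect that there are no exceptions at all in Theorem~\ref{finite}, as is the case for $n=2$ by \cite{LP}, but we do not prove this. The method says nothing about generically finite maps when $d=n+2$.

Varieties are complex, except where we explicitly reduce modulo $p$.

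\section{The trace and the Jacobian ideal}

Let $S=\bC[x_0,\dots,x_{n+1}]$, and let $X$ be defined by $F=\sum_u a_uu$, where $u$ runs over the monomials of degree $d$. We say that $X$ is \emph{generic} if the $a_u$ are algebraically independent over $\bQ$. A very general hypersurface is generic. Any two generic hypersurfaces of the same dimension and degree are conjugate under an automorphism of $\bC$, so they have the same algebraic properties.

\begin{definition}
A pair $(n,d)$ with $n\ge2$ and $d\ge n+3$ is \emph{exceptional} if a generic $X$ has a dominant rational map $f\colon X\dashrightarrow Y$ of finite degree $e\ge2$ to a smooth projective non-uniruled variety.
\end{definition}

In Sections 1--5 we fix such a map. We put
\[
k=d-n-2\ge1,\qquad R=S/(F),\qquad J=(F_0,\dots,F_{n+1}),
\]
where $F_i=\partial F/\partial x_i$. Thus $K_X=\cO_X(k)$. We write $H$ for the hyperplane class and for its pull-backs.

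\begin{lemma}\label{degree}
We have $e\ge k+2$.
\end{lemma}

\begin{proof}
We may assume that the rational Hodge structure $H^n(X,\bQ)_{\rm prim}$ is irreducible, since this holds for very general $X$ \cite[\S10.3]{PS}. The cohomology of $Y$ defines a Hodge substructure whose $(n,0)$-part is $f^*H^0(K_Y)$. This part is not all of $H^0(K_X)$, because $K_X$ is very ample and $e\ge2$. Hence $H^0(K_Y)=0$, and every canonical form on $X$ has trace zero. If $e\le k+1$, some form of degree $k$ vanishes at exactly $e-1$ points of a general fiber of $f$. Its trace is not zero, a contradiction.
\end{proof}

Choose a birational morphism $\pi\colon Z\to X$, with $Z$ smooth and projective, such that $g=f\circ\pi$ is a morphism. Let $K_{Z/X}$ and $K_{Z/Y}$ be the ramification divisors, and set
\[
L=g^*K_Y,\qquad \Delta=K_{Z/X}-K_{Z/Y},\qquad \cI=\pi_*\cO_Z(K_{Z/X}+\Delta).
\]
Then $L\sim kH+\Delta$. The positive part of $\Delta$ is $\pi$-exceptional, so $\cI$ is an ideal sheaf on $X$, and $H^0(qL+tH)\subset R_{qk+t}$ for $q\ge0$. Let $I\subset S$ be the saturated ideal of the subscheme defined by $\cI$, and let $A=I/(F)$. We have
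\[
E:=g^*H^0(2K_Y)\ \subset\ H^0(K_Z+L)=A_{2k}\ \subset\ H^0(2K_X)=R_{2k}.
\]
The trace $g_*K_Z\to K_Y$ induces $\Tr\colon A_{2k}\to H^0(2K_Y)$. It is multiplication by $e$ on $E$, so $A_{2k}=E\oplus\ker\Tr$.

\begin{proposition}\label{yukawa}
The kernel of $\Tr$ is contained in $J/(F)$.
\end{proposition}

\begin{proof}
The morphisms $\pi$ and $g$ spread out to smooth projective families over a finitely generated subring $\Lambda\subset\bC$ containing the $a_u$. After localizing, $\Lambda$ is smooth over the polynomial ring $\bZ[a_u]$. Therefore, for every $G\in S_d$, the first order deformation $F+\eps G$ of $X$ extends to a deformation of $\pi$ and $g$. The Kodaira--Spencer classes satisfy $d\pi(\theta_Z)=\pi^*\theta_X$ and $dg(\theta_Z)=g^*\theta_Y$. Their $n$-th powers $\theta_X^n\in H^n(X,-K_X)$, $\theta_Z^n$ and $\theta_Y^n$ are related in the same way. By the projection formula, the Serre duality pairings satisfy
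\[
\langle w,\theta_X^n\rangle=\langle \pi^*w,\theta_Z^n\rangle=\langle \Tr w,\theta_Y^n\rangle\qquad\text{for } w\in A_{2k}.
\]
Up to a nonzero constant, the left side is the class of $wG^n$ in the socle $(S/J)_{2k+nd}$ of the Gorenstein ring $S/J$. This is the formula for the Yukawa coupling, see \cite{CG} and \cite[Chapter 6]{V2}. It is usually stated when $w$ is a product of two canonical forms, and these products span $R_{2k}$. The powers $G^n$ span $S_{nd}$. Hence $\Tr w=0$ implies $wS_{nd}\subset J$, and then $w\in J$ by Macaulay duality.
\end{proof}

\begin{corollary}\label{upper}
For every $i<2k$ we have
\[
\dim A_i\le 2(n+2)\binom{k}{n+1}\qquad\text{and}\qquad \dim\big((I+J)/J\big)_i\le\dim E .
\]
\end{corollary}

\begin{proof}
Choose linear forms $l,l'$ with $l/l'\notin\bC(Y)$. The ratio of two nonzero elements of $E$ lies in $\bC(Y)$, so $w\mapsto(lw,l'w)$ embeds $A_{2k-1}$ in $(A_{2k}/E)^2$. By Proposition~\ref{yukawa},
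\[
\dim A_{2k}/E\le\dim J_{2k}\le(n+2)\dim S_{k-n-1}=(n+2)\binom k{n+1}.
\]
Since $\dim A_i$ is nondecreasing, this gives the first inequality.

Multiplication by a general linear form $(S/J)_i\to(S/J)_{i+1}$ is injective if $2i<2k+nd$, and in particular if $i<2k$. Indeed, this is an open condition on $F$, defined over $\bQ$, and for the Fermat polynomial it follows from the hard Lefschetz theorem for $(\bP^{d-2})^{n+2}$ (see \cite{St}). So it suffices to prove the second inequality for $i=2k$, where it follows from Proposition~\ref{yukawa}.
\end{proof}

We also need to estimate $\dim E$. If $E\neq0$, let $2M$ be the moving part of $|E|$ on a smooth model of $X$ on which this moving part is free. If $E=0$, let $M=0$. Define
\[
P(t)=\frac{(M+tH)^n}{d},\qquad \lambda(t)=P(t)^{1/n}-t\qquad(t\ge0).
\]
The classes $M$ and $H$ are nef and $kH-M$ is $\bQ$-effective. So $P$ is monic with nonnegative coefficients, and $0\le\lambda(t)\le k$. The function $\lambda$ is nondecreasing, by the inequality $((D_1+D_2)^n)^{1/n}\ge (D_1^n)^{1/n}+(D_2^n)^{1/n}$ for nef classes \cite[\S1.6]{Laz}. If $E\ne0$, then $\bigoplus_{q,t} E^qR_t$ is the bigraded coordinate ring of the graph of the map given by $|E|$. Therefore
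\begin{equation}\label{graph}
\dim E^qR_t=\frac{(2qM+tH)^n}{n!}+O\big((q+t)^{n-1}\big)\qquad\text{for large } q,t.
\end{equation}

\begin{lemma}\label{dimE}
For every integer $0\le j\le k+1$ we have
\[
\dim E\le \frac d{n!}\cdot\frac{2^n}{j+1}\,P\Big(\frac{j+n}2\Big).
\]
\end{lemma}

\begin{proof}
We may assume $E\ne0$. Choose linear forms such that $l/l'$ generates $\bC(X)$ over $\bC(Y)$. Since $j<e$ by Lemma~\ref{degree}, the subspaces $l^il'^{\,j-i}E$ for $0\le i\le j$ are independent. Hence $r:=\dim ER_j\ge(j+1)\dim E$.

Take affine coordinates $z_1,\dots,z_n$ which are local parameters at a point of $X$, and a basis $w_1,\dots,w_r$ of $ER_j$ whose power series have distinct initial monomials. The elements $w_i^qz^\beta$ with $0\le\beta_1,\dots,\beta_n<q$ also have distinct initial monomials. Thus $rq^n\le\dim E^qR_{q(j+n)}$, and we conclude by letting $q\to\infty$ in \eqref{graph}.
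\end{proof}

\section{Reduction modulo $p$}

After a linear change of coordinates over $\bQ$, we may assume that $x_0$ and $x_1$ are both nonzerodivisors on $S/I$. Since $Y$ is not uniruled, $K_Y$ is pseudo-effective \cite{BDPP}, and so $4L+H$ is big. We fix positive integers $s_1,s_2$ and nonzero sections
\[
Q_1\in H^0(L+s_1H),\qquad Q_2\in H^0(4s_2L+s_2H).
\]

Enlarge the ring $\Lambda$ from the proof of Proposition~\ref{yukawa} so that all these data are defined over it, keeping it smooth over $\bZ[a_u]$. For a large prime $p$, let $\bK$ be the residue field at a generic point of $\operatorname{Spec}\Lambda/p\Lambda$. \emph{From now until the end of Section 5 we use the same letters for the reductions of our objects over $\bK$.} By generic freeness \cite[Lemma 8.1]{HR} and generic base change, after localizing $\Lambda$ we may assume the following.
\begin{enumerate}
\item The varieties $X$ and $Z$ remain smooth and geometrically integral, $\pi$ remains birational, and $\cI=\pi_*\cO_Z(K_{Z/X}+\Delta)$.
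\item The Hilbert functions of $I$, $J$ and $I+J$, and the numbers $\dim E^qR_t$, are unchanged.
\item The sections $Q_1,Q_2$ remain nonzero, and $x_0,x_1$ remain nonzerodivisors on $S/I$.
\end{enumerate}

For an ideal $\mathfrak a$, let $\mathfrak a^{[p]}$ be the ideal generated by the $p$-th powers of its elements. It is stable under every derivation. Since Frobenius is flat on $S$, the elements $x_0$ and $x_1$ are nonzerodivisors on $S/I^{[p]}$. For homogeneous ideals $\mathfrak b\subset\mathfrak a$ of $S$ we have
\begin{equation}\label{frob}
\dim(\mathfrak a^{[p]}/\mathfrak b^{[p]})_D\le p^{n+1}\max_{i\le D/p}\dim(\mathfrak a/\mathfrak b)_i .
\end{equation}
Indeed, over $\overline\bK$ every polynomial is uniquely a sum $\sum h_\beta^px^\beta$ with $0\le\beta_i<p$, and it lies in $\mathfrak a^{[p]}$ exactly when all $h_\beta$ lie in $\mathfrak a$. Exactly $p^{n+1}$ of the exponents satisfy $|\beta|\equiv D \pmod p$.

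We put $\kappa=k+\frac12$ and $v=pk+\frac{p-1}2$.

\begin{lemma}\label{seed}
There are subspaces $V_0\subset R_v$ such that $F^{p-1}V_0\subset I^{[p]}/(F^p)$ and, for every $t>0$,
\[
\lim_{p\to\infty}\frac{n!}{dp^n}\dim V_0R_{\lfloor pt\rfloor}=P(t).
\]
\end{lemma}

\begin{proof}
If $E\ne0$, take $Q_1E^{(p-1)/2}$. If $E=0$, write $p=4s_2q+r$ with $0\le r<4s_2$, and take the line spanned by $Q_1^rQ_2^q$. In both cases we multiply by a power of $x_0$ to get a subspace $V_0$ of $H^0(pL+\frac{p-1}2H)\subset R_v$. The limit follows from \eqref{graph} in the first case and is clear in the second.

We claim that $\pi_*\cO_Z(p\Delta)\subset\cI^{[p]}$. We may work over $\overline\bK$. In \'etale coordinates $z_1,\dots,z_n$ on $X$, write a local section as $h=\sum h_\beta^pz^\beta$ with $0\le\beta_i<p$. Then $h_\beta\,dz$ is the image of $h\prod z_i^{p-1-\beta_i}dz$ under the Cartier operator. The latter form pulls back to a section of $K_Z+p\Delta$, and the Cartier operator on $Z$ sends sections of $K_Z+p\Delta$ to sections of $K_Z+\Delta$. Hence $h_\beta\in\cI$, which proves the claim.

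So $F^{p-1}V_0\subset I^{[p]}/(F^p)$ holds after inverting $x_0$. It then holds as stated, since $x_0$ is a nonzerodivisor on $S/I^{[p]}$.
\end{proof}

The field $\bK$ is finitely generated and separable over $\bF_p(a_u)$. Thus the derivations $\partial/\partial a_u$ extend to commuting derivations $\partial_u$ of $\bK$. They act on $S$ through the coefficients, and $\partial_uF=u$. For a monomial $w$ of degree $d-1$, the derivation
\begin{equation}\label{xi}
\xi=x_i\partial_{wx_j}-x_j\partial_{wx_i}
\end{equation}
kills $F$. So it commutes with multiplication by $F$ and acts on $R$, raising degrees by one. Let $\Xi$ be the set consisting of the operators \eqref{xi} and the multiplications by the variables. All the operators in $\Xi$ and all the $\partial_u$ commute with one another.

For integers $\tau\ge0$, define $V_{\tau+1}$ inductively as the $\bK$-span of the elements $\xi_1\cdots\xi_pQ$ with $\xi_i\in\Xi$ and $Q\in V_\tau$. Then
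\[
V_\tau\subset R_{v+p\tau},\qquad V_\tau R_p\subset V_{\tau+1},\qquad F^{p-1}V_\tau\subset I^{[p]}/(F^p).
\]
Put $\bar J=J^{[p]}R$. For $t>0$ we define
\begin{align*}
\varphi_\tau(t)&=\lim_p\frac{n!}{dp^n}\dim V_\tau R_{\lfloor pt\rfloor},\\
\psi_\tau(t)&=\lim_p\frac{n!}{dp^n}\dim\big(V_\tau R_{\lfloor pt\rfloor}\cap\bar J\,\big).
\end{align*}
The functions under the limit are nondecreasing in $t$ and locally uniformly bounded. By Helly's theorem, all these limits exist along a suitable sequence of primes, which we fix. For a vector space $U$ depending on $p$ we write
\[
\|U\|=\lim_p\frac{n!}{dp^{n+1}}\dim U,
\]
passing to a subsequence whenever necessary. In all these limits $n$, $d$ and $f$ are fixed.

We will use the following weak form of Macaulay's theorem.

\begin{lemma}\label{macaulay}
Let $\cM$ be a graded submodule of a finite direct sum of copies of $R$, or of copies of $S^\circ=\bK[x_0,\dots,x_n]$. Then $\dim\cM_t/\binom{t+n}n$ is nondecreasing for $t\ge0$.
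\end{lemma}

\begin{proof}
The ring $R$ is free over $S^\circ$ with basis $1,x_{n+1},\dots,x_{n+1}^{d-1}$, so it embeds in $(S^\circ)^d$ as a graded module. Passing to initial terms, we may assume that $\cM$ is a monomial ideal of $S^\circ$. Give the pair $(x^\beta,x_ix^\beta)$ the weight $\beta_i+1$. The pairs starting at a given monomial of degree $t$ have total weight $t+n+1$, and those ending at a given monomial of degree $t+1$ have total weight $t+1$. Hence $(t+n+1)\dim\cM_t\le(t+1)\dim\cM_{t+1}$.
\end{proof}

\begin{lemma}\label{growth}
The functions $\varphi_\tau$ have the following properties.
\begin{enumerate}
\item $\varphi_0=P$, and $(t+\tau)^n\le\varphi_\tau(t)\le(t+\kappa+\tau)^n$.
\item $\varphi_\tau(t)/(t+\kappa+\tau)^n$ is nondecreasing.
\item $\varphi_\tau(t)/t^n$ is nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma~\ref{seed} and $V_0R_{p\tau}\subset V_\tau\subset R_{v+p\tau}$. Part (2) is Lemma~\ref{macaulay} for the ideal $V_\tau R$. The $S^\circ$-module $\bigoplus_{i\ge d}V_\tau R_i$ is generated by $V_\tau R_d$, and Lemma~\ref{macaulay} applied to its module of relations gives (3).
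\end{proof}

\section{Derivatives with respect to the coefficients}

Let $U$ be a finite dimensional subspace of $S/(F^p)$. For $0\le j<p$, let $\gr_jU\subset R$ be the space of classes of the polynomials $B$ with $F^{p-1-j}B\in U$. These are the graded pieces of the $F$-adic filtration, so $\dim U=\sum_j\dim\gr_jU$.

Fix an integer $\tau\ge0$ and positive integers $\mu,\nu,a$ with
\[
\mu+\nu=d,\qquad a\le\mu .
\]
Let $U_\tau\subset S/(F^p)$ be the $\bK$-span of the elements
\[
\partial_{u_1}\cdots\partial_{u_j}(F^{p-1}Q),\qquad 0\le j<p,\quad Q\in V_\tau,
\]
where all the monomials $u_i$ are divisible by $x_0^\mu$. It lies in degree $D=(p-1)d+v+p\tau$. We set
\[
U'_\tau=\{\Psi\in S/(F^p)\ :\ x_0^{ap}\Psi\in U_\tau\}.
\]
Both $U_\tau$ and $U'_\tau$ are contained in $I^{[p]}/(F^p)$, because $I^{[p]}$ is stable under derivations and $x_0$ is a nonzerodivisor modulo $I^{[p]}$. The space $U'_\tau$ lies in degree $D-ap$, and
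\begin{equation}\label{low}
D-ap<2kp\qquad\text{if } a\ge n+3+\tau .
\end{equation}

\begin{proposition}\label{key}
With this notation the following hold.
\begin{enumerate}
\item $\gr_jU_\tau\supset x_0^{j\mu}V_\tau R_{j\nu}$ for $0\le j<p$. In particular $\|U_\tau\|\ge\varphi_\tau(\nu)/(n+1)$.
\item For every $t>0$,
\[
\|U_\tau\|-\|U'_\tau\|\le\frac{a^2}{\mu t}\,\varphi_{\tau+1}\Big(\frac{a\nu}\mu+t\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For $0<i<p$ we have $\partial_u(F^iB)\equiv iF^{i-1}uB$ modulo $F^i$, and $i\neq0$ in $\bK$. This gives the inclusion in (1). Summing over $j$ and using Lemma~\ref{growth}(3), we get
\[
\|U_\tau\|\ge\frac1\nu\int_0^\nu\varphi_\tau(t)\,dt\ge\frac{\varphi_\tau(\nu)}{n+1}.
\]

For (2) we have to bound the dimension of the image of $U_\tau$ in $S/(F^p,x_0^{ap})$. Since $x_1$ is a nonzerodivisor on this graded ring, we may set $x_1=1$.

Write a monomial divisible by $x_0^\mu$ as a product of variables $u=y_1\cdots y_d$, with $y_1=\dots=y_\mu=x_0$. Put $w_i=x_1^iy_{i+1}\cdots y_d$. Then $\xi_i=x_1\partial_{w_i}-y_{i+1}\partial_{w_{i+1}}$ belongs to $\Xi$. With $\partial_*=\partial_{x_1^d}$ and $x_1=1$ we obtain
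\[
\partial_u=\sum_{i=0}^{d-1}y_1\cdots y_i\,\xi_i+u\,\partial_* .
\]
The terms of this sum are of two kinds:
\begin{enumerate}
\item[(a)] $x_0^i\xi$, with $\xi\in\Xi$;
\item[(b)] $x_0^\mu x^\beta\xi$ or $x_0^\mu x^\beta\partial_*$, with $\xi\in\Xi$ and $|\beta|\le\nu$.
\end{enumerate}
Expand a product $\partial_{u_1}\cdots\partial_{u_j}$ with $j<p$ accordingly. All the factors commute. A summand with at least $ap/\mu$ factors of kind (b) is divisible by $x_0^{ap}$. Every other summand sends $F^{p-1}Q$, for $Q\in V_\tau$, to an element of the form
\begin{equation}\label{terms}
x_0^r\,\partial_*^i(F^{p-1}w),\qquad i<\frac{ap}\mu,\qquad w\in W:=V_{\tau+1}R_{\lfloor ap\nu/\mu\rfloor}.
\end{equation}

The $\bK[x_0]$-module generated by $W$ in the domain $R/(x_1-1)$ is finitely generated and torsion free. So it has a basis $e_1,\dots,e_\rho$. By the Leibniz rule, the elements \eqref{terms} lie in the $\bK[x_0]$-module generated by the $\partial_*^i(F^{p-1}e_l)$ with $i<ap/\mu$ and $1\le l\le\rho$. Reducing modulo $x_0^{ap}$, we find
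\[
\dim U_\tau-\dim U'_\tau\le ap\,\lceil ap/\mu\rceil\,\rho .
\]
On the other hand, $W$ contains $\rho$ elements which are independent over $\bK[x_0]$. Hence $(\lfloor pt\rfloor+1)\rho\le\dim WR_{\lfloor pt\rfloor}$. The last two inequalities give (2).
\end{proof}

\section{Degrees comparable to the dimension}

In this section $d\le Cn$ for a fixed constant $C$. When $n$ is large, the loss in Proposition~\ref{key}(2) is small for a suitable bounded $\tau$.

\begin{lemma}\label{half}
Let $0<\eps<1/2$. There is an integer $\tau_0\ge1$, depending only on $\eps$, with the following property. Suppose that $d\le Cn$, that $n$ is large in terms of $C$ and $\eps$, and that
\[
\nu\ge\max(\tau_0,\eps\kappa),\qquad a\le(1-2\eps)\mu .
\]
Then there is $\tau<\tau_0$ such that
\[
\|U'_\tau\|\ge\frac{(\nu+\tau)^n}{2(n+1)}.
\]
\end{lemma}

\begin{proof}
Put $q=1+\eps^2/3$, and choose $\tau_0\ge1/\eps$ with $q^{\tau_0}\ge6/\eps$. We have $a\nu/\mu+1\le(1-\eps)\nu$ and $\nu+\kappa+\tau_0\le3\nu/\eps$. For $\tau<\tau_0$, Proposition~\ref{key}(2) with $t=1$ and Lemma~\ref{growth}(2) give
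\[
\|U_\tau\|-\|U'_\tau\|\le d\,\varphi_{\tau+1}((1-\eps)\nu)\le d\,q^{-n}\varphi_{\tau+1}(\nu).
\]
If the right side is at most $\varphi_\tau(\nu)/(2n+2)$ for some $\tau<\tau_0$, we conclude by Proposition~\ref{key}(1) and Lemma~\ref{growth}(1). Otherwise
\[
\Big(\frac3\eps\Big)^n\ge\frac{\varphi_{\tau_0}(\nu)}{\varphi_0(\nu)}\ge\Big(\frac{q^n}{2d(n+1)}\Big)^{\tau_0}.
\]
This gives $2^n\le(2Cn(n+1))^{\tau_0}$, which is false for large $n$.
\end{proof}

We begin with the degrees closest to $n+2$.

\begin{proposition}\label{small}
There is $\delta>0$ such that only finitely many exceptional pairs satisfy $k\le\delta n$.
\end{proposition}

\begin{proof}
Take $\eps=1/48$, let $\tau_0$ be as in Lemma~\ref{half}, and let $\delta\le1/(2\tau_0)$. Suppose that $k\le\delta n$ and that $n$ is large. Then $2k\le d\le2n+2$. Put
\[
\nu=\tau_0k,\qquad\mu=d-\nu\ge n/2,\qquad a=\lfloor(1-2\eps)\mu\rfloor\ge\tfrac{15}{16}\mu ,
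\]
and let $\tau<\tau_0$ be given by Lemma~\ref{half}. We will bound $\|U'_\tau\|$ from above.

Since $k\le n$, Corollary~\ref{upper} shows that $I$ has no nonzero element of degree less than $2k$. Let $\widetilde U\subset S_D$ be the space of polynomials which are divisible by $x_0^{ap}$ and whose class lies in $U_\tau$. Then $\dim\widetilde U\ge\dim U'_\tau$. The derivations that define $U_\tau$ preserve the ideal $(F,x_0^\mu)$, so
\[
\widetilde U\subset I^{[p]}\cap(F,x_0^\mu)^{p-1}.
\]

We filter $\widetilde U$ by the order of vanishing $r$ along $x_0=0$. We have $ap\le r\le D$, so there are at most $2pd$ values of $r$. Let $S'=\bK[x_1,\dots,x_{n+1}]$, let $\mathfrak n$ be its irrelevant ideal, and let $F'=F|_{x_0=0}$. Fix $r$ and put
\[
j=\min(\lfloor r/\mu\rfloor,p-1),\qquad i=p-1-j\le p(1-a/\mu)\le p/16 .
\]
Let $\Psi\in\widetilde U$ have order $r$, with leading coefficient $\Psi_r\in S'$. Since $\Psi/x_0^r\in I^{[p]}$, we have $\Psi_r\in(\mathfrak n^{2k})^{[p]}$. If $i>0$, then $\Psi\in(F^i,x_0^{(j+1)\mu})$ and $r<(j+1)\mu$. So in all cases $\Psi_r=F'^{\,i}B$, where $B$ has degree
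\[
D_r=v+p\tau+jd-r\le p(\kappa+\tau+\nu).
\]
Thus the $r$-th graded piece of $\widetilde U$ embeds in the kernel of the map
\[
S'_{D_r}\longrightarrow S'/(\mathfrak n^{2k})^{[p]},\qquad B\longmapsto F'^{\,i}B .
\]

The matrix of this map has entries in the polynomial ring $\bF_p[a_u]$, so the dimension of the kernel cannot drop when we specialize $F'$. Since $d\le2n+2$, we can specialize $F'$ to a monomial whose exponents are all at most $2$. The kernel is then spanned by monomials, and each of them is divisible by $x^{(p-2i)\gamma}$ for some $\gamma$ with $|\gamma|=2k$. The quotient has degree
\[
D_r-2k(p-2i)\le p\big(\kappa+\tau+\nu-\tfrac74k\big)\le p\big(\nu+\tau-\tfrac14k\big).
\]
Summing over $\gamma$ and $r$, we obtain
\[
\frac{(\nu+\tau)^n}{2(n+1)}\le\|U'_\tau\|\le2\binom{2k+n}n\Big(\nu+\tau-\frac k4\Big)^n .
\]
Since $\nu+\tau\le2\tau_0k$, this implies
\[
\exp\Big(\frac n{8\tau_0}\Big)\le4(n+1)\binom{2k+n}n\le4(n+1)\exp\big(n\,h(\delta)\big),
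\]
where $h(\delta)=(1+2\delta)\log(1+2\delta)-2\delta\log(2\delta)$. We choose $\delta$ so small that $h(\delta)<1/(8\tau_0)$. Then $n$ is bounded, and so is $d$.
\end{proof}

\begin{proposition}\label{middle}
For all $\delta,C>0$, only finitely many exceptional pairs satisfy $k\ge\delta n$ and $d\le Cn$.
\end{proposition}

\begin{proof}
Put $\eta=\min(\delta/2,1/4)$ and $\eps=\eta/10$, and take
\[
\mu=\lfloor(1+\eta)n\rfloor,\qquad a=\lfloor(1+\eta/2)n\rfloor,\qquad\nu=d-\mu\ge\max(k/2,\,k-n/4).
\]
For large $n$ the hypotheses of Lemma~\ref{half} hold, and $a\ge n+3+\tau_0$. By \eqref{low}, the space $U'_\tau$ lies in $I^{[p]}/(F^p)$ in a degree less than $2kp$. So \eqref{frob} and Corollary~\ref{upper} give
\[
\frac d{n!}\cdot\frac{\nu^n}{2(n+1)}\le2(n+2)\binom k{n+1}.
\]
In particular $k>n$. By the inequality of arithmetic and geometric means, $\binom k{n+1}\le(k-n/2)^{n+1}/(n+1)!$. Therefore
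\[
\Big(1+\frac1{4C}\Big)^n\le\Big(\frac{k-n/4}{k-n/2}\Big)^n\le4(n+2),
\]
and $n$ is bounded.
\end{proof}

\section{Degrees large compared to the dimension}

When $d/n$ is large, the first inequality of Corollary~\ref{upper} is not enough. We must produce elements of $I$ outside the Jacobian ideal, and for this we need the syzygies of $\bar J$. Put $D_0=p(2d-3)$.

\begin{lemma}\label{syz}
Every homogeneous relation $\sum B_iF_i^p=0$ in $R$ of degree less than $D_0$ is a multiple of the Euler relation $\sum x_i^pF_i^p=0$.
\end{lemma}

\begin{proof}
Let $\cK$ be the kernel of $(F_i)\colon\cO_X(1)^{n+2}\to\cO_X(d)$, so that $\cK/\cO_X=T_X$. We denote Frobenius pull-back by the exponent $(p)$. A relation of degree $b$ is a section of $\cK^{(p)}(b-pd)$, so it suffices to show that $T_X^{(p)}(b-pd)$ has no nonzero section.

We have $T_X=\Omega_X^{n-1}(-k)\subset(\bigwedge^{n-1}\cK^*)(-k)$. The bundle $\bigwedge^{n-1}\cK^*$ has a Koszul resolution of length $n-1$ whose $i$-th term is a sum of copies of $\cO_X(-(n-1-i)-id)$. It remains exact after Frobenius pull-back. Since $H^i(\cO_X(t))=0$ for $0<i<n$ and all $t$, every section of $(\bigwedge^{n-1}\cK^*)^{(p)}(b-pd-pk)$ lifts to a sum of copies of $\cO_X(b-p(d+k+n-1))=\cO_X(b-D_0)$. So it is zero if $b<D_0$.
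\end{proof}

\begin{lemma}\label{jac}
Let $\Phi\in S$ and $G\in R$ be homogeneous.
\begin{enumerate}
\item If $0\le r<p$, and $F^r\Phi\in J^{[p]}$ has degree less than $D_0$, then the class of $\Phi$ lies in $\bar J$.
\item If $x_0^rG$ and $x_1^rG$ lie in $\bar J$, and $\deg G+2r<D_0$, then $G\in\bar J$.
\item Let $\tau\le n/2$ and $c=n-\tau-\frac12$. Then $\psi_\tau(t)/(t-c)^n$ is nondecreasing for $c<t<d-\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r\ge1$ and $F^r\Phi=\sum B_iF_i^p$. By Lemma~\ref{syz}, $B_i=Bx_i^p+FB_i'$. By Euler's formula, $F^{r-1}(\Phi-d^pBF^{p-r})=\sum B'_iF_i^p$. We conclude by induction on $r$.

(2) Write $x_0^rG=\sum B_iF_i^p$ and $x_1^rG=\sum B'_iF_i^p$. By Lemma~\ref{syz}, $x_1^rB_i-x_0^rB'_i=Tx_i^p$ for some $T\in R$. Since $F$ is generic, $x_0,x_1,x_2$ is a regular sequence on $R$. Taking $i=2$, we get $T=x_1^rT_1-x_0^rT_2$. Then $x_0^r$ divides $B_i-T_1x_i^p$ for every $i$, and so $G\in\bar J$.

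(3) By Lemma~\ref{syz}, in degrees less than $D_0$ the rule
\[
\sum B_iF_i^p\longmapsto(x_0^pB_i-x_i^pB_0)_{1\le i\le n+1}
\]
gives a well defined map $\bar J\to R^{n+1}$ which commutes with multiplication. It is injective, because $x_0,x_1$ is a regular sequence, and it lowers degrees by $p(d-2)$. So it sends $V_\tau R_{\lfloor pt\rfloor}\cap\bar J$ into degree $p(t-c)+O(1)$. We apply Lemma~\ref{macaulay} to the submodule generated by the image. For $t<d-\tau$ all the degrees involved in $\bar J$ are less than $D_0$.
\end{proof}

\begin{proposition}\label{large}
There is an absolute constant $C$ such that every exceptional pair satisfies $d\le Cn$.
\end{proposition}

\begin{proof}
We write $\ll$ and $\gg$ for inequalities that hold up to a positive absolute constant. We assume that $d/n$ is larger than a suitable absolute constant, and we prove $d\ll n$. Put
\[
\mu=\lfloor d/20\rfloor,\quad\nu=d-\mu,\quad a=3n,\quad m=0.9\,d,\quad m'=0.95\,d,
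\]
and let $\lambda=\lambda(m)$ and $y=\lambda+n$. By Lemma~\ref{growth}(1), $\varphi_{\lfloor n/2\rfloor+1}(m)\le3^n\varphi_0(m)$. So we can choose $\tau\le n/2$ with
\begin{equation}\label{choice}
\varphi_{\tau+1}(m)\le9\,\varphi_\tau(m).
\end{equation}
Let $\Sigma$ be the interval $[m-m/n,\,m]$, and set
\[
\Gamma=\frac1\nu\int_\Sigma(\varphi_\tau-\psi_\tau)\,dt,\qquad
\alpha=\frac{n!}d\max_{i<2k}\dim\big((I+J)/J\big)_i .
\]

\emph{Step 1: lower bounds for $\Gamma$.} Let $t\in\Sigma$ and $c=n-\tau-\frac12\ge n/4$. By Lemma~\ref{jac}(3) and Lemma~\ref{growth}(3),
\[
\psi_\tau(t)\le\Big(\frac{t-c}{m'-c}\Big)^n\varphi_\tau(m')\le\Big(\frac{1-c/t}{1-c/m'}\Big)^n\varphi_\tau(t)\le\Big(1-\frac c{18d}\Big)\varphi_\tau(t).
\]
Also $\varphi_\tau(t)\ge(1-1/n)^n\varphi_\tau(m)\ge\varphi_\tau(m)/4$. Hence
\begin{equation}\label{G1}
\Gamma\gg\frac{\varphi_\tau(m)}d\ge\frac{P(m)}d\gg(m+\lambda)^{n-1}.
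\end{equation}

Next put $s=t+\tau\le0.91\,d$. We use the inclusion $V_0R_{p\tau}\subset V_\tau$, Lemma~\ref{jac}(3) for $\tau=0$, and the fact that $P$ is monic with nonnegative coefficients. These give
\begin{align*}
\varphi_\tau(t)-\psi_\tau(t)&\ge P(s)-\psi_0(s)\ge P(s)-(s/m')^nP(m')\\
&\ge(1-s/m')\,(P(s)-s^n)\gg P(m)-m^n\ge\lambda(m+\lambda)^{n-1}.
\end{align*}
So $\Gamma\gg\frac\lambda n(m+\lambda)^{n-1}$. Together with \eqref{G1} this yields
\begin{equation}\label{G2}
\Gamma\gg\frac yn(m+\lambda)^{n-1}.
\end{equation}

\emph{Step 2: we have $\alpha\ge\Gamma/4$.} Let $b$ be the right side of Proposition~\ref{key}(2) for $t=d/4$. We have $a\nu/\mu\le d/4$ and $\kappa+\tau+1\le d$. So Lemma~\ref{growth}(2) and \eqref{choice} give
\[
b\ll\frac{n^2}{d^2}\,\varphi_{\tau+1}(d/2)\le\frac{n^2}{d^2}\Big(\frac{15}{19}\Big)^n\varphi_{\tau+1}(m)\ll\frac{\varphi_\tau(m)}{d^2}.
\]
Since $d$ is large, \eqref{G1} shows that $b\le\Gamma/4$.

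Let $N$ be the part of $I^{[p]}/(F^p)$ of degree $D-ap$. By \eqref{low}, this degree is less than $2kp$, and hence less than $D_0$. Consider the integers $j$ with $j\nu/p\in\Sigma$. They satisfy $j<p$ and $r_j:=j\mu-ap\ge0$. Define
\[
W_j=\{G\in V_\tau R_{j\nu}\ :\ x_0^{r_j}G\in\gr_jN\ \text{ and }\ x_1^{r_j}G\in\gr_jN\}.
\]
We have $U'_\tau\subset N$ and $x_0^{ap}\gr_jU'_\tau\subset\gr_jU_\tau$. So by Proposition~\ref{key}(1), the first condition defines a subspace of codimension at most $\dim\gr_jU_\tau-\dim\gr_jU'_\tau$. The second condition is treated in the same way, by exchanging $x_0$ and $x_1$ in Section 3. By Proposition~\ref{key}(2) we get $\|\bigoplus_jV_\tau R_{j\nu}/W_j\|\le2b$. Therefore
\[
\Big\|\bigoplus_jW_j/(W_j\cap\bar J)\Big\|\ge\Gamma-2b\ge\Gamma/2 .
\]

For $G\in W_j$ we have $\deg G+2r_j\le p(\kappa+\tau+m+2\mu-2a)<D_0$. So by Lemma~\ref{jac}(2), $W_j/(W_j\cap\bar J)$ embeds in the sum of two copies of $\gr_jN/(\gr_jN\cap\bar J)$. Let $N'=N\cap(J^{[p]}/(F^p))$. By Lemma~\ref{jac}(1) we have $\gr_jN'\subset\bar J$, and it follows that $\|N/N'\|\ge\Gamma/4$. Finally, $N/N'$ embeds in $(I+J)^{[p]}/J^{[p]}$, so \eqref{frob} gives $\alpha\ge\Gamma/4$.

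\emph{Step 3: conclusion.} The first inequality of Corollary~\ref{upper} gives $\alpha\le3d^n$. We combine the second one with Lemma~\ref{dimE} for $j=\lfloor y/2\rfloor$. Since $y<d$, we have $j\le k+1$ and $(j+n)/2\le m$. As $\lambda(t)$ is nondecreasing, we get
\[
\alpha\le\frac{(j+n+2\lambda)^n}{j+1}\le5\Big(\frac{5y}2\Big)^{n-1}.
\]
Put $\omega=\frac{5y}{2(m+\lambda)}$, and note that $\omega\le5/2$. By \eqref{G2} and Step 2, the two upper bounds for $\alpha$ give
\begin{equation}\label{final}
\frac yn(m+\lambda)^{n-1}\ll d^n\qquad\text{and}\qquad\frac yn\ll\omega^{n-1}.
\end{equation}

If $\omega\le1$, then $y/n\ll\omega\ll y/d$, and so $d\ll n$. If $\omega>1$, then $3\lambda>2m-5n$, and so $\lambda\ge d/2$. The first inequality in \eqref{final} gives $(1.4)^{n-1}\ll n$, so $n$ is bounded by an absolute constant. The second then gives $d/n\le2y/n\ll1$.
\end{proof}

\section{Proof of Main Theorem}

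\begin{proof}[Proof of Theorem~\ref{finite}]
By Proposition~\ref{large}, every exceptional pair satisfies $d\le Cn$. Let $\delta$ be as in Proposition~\ref{small}. Only finitely many exceptional pairs have $k\le\delta n$ by that proposition, and only finitely many have $k\ge\delta n$ by Proposition~\ref{middle}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{fields}]
Let $d_0$ be larger than the degree of every exceptional pair, and let $X$ be generic of degree $d\ge\max(n+3,d_0)$. Suppose that $Y$ is not rationally connected. Let $Y'$ be a smooth projective model of the base of its maximal rationally connected fibration. Then $r=\dim Y'$ is positive, and $Y'$ is not uniruled by \cite{GHS}.

If $r=n$, then $X\dashrightarrow Y'$ is birational because $(n,d)$ is not exceptional. Hence $f$ is birational.

Suppose that $r<n$. We claim that $Y'$ has a nonzero holomorphic $r$-form. This is clear for $r=1$. For $r\ge2$, cut $X$ with a general linear subspace of dimension $r+1$ defined over $\bQ$. The section $X'$ is a generic hypersurface of dimension $r$ and degree $d$, and it dominates $Y'$. Since $(r,d)$ is not exceptional, $X'$ is birational to $Y'$, and the claim follows. Pulling the form back to $X$ contradicts the vanishing of $H^0(X,\Omega_X^r)$ given by the Lefschetz hyperplane theorem. This proves Theorem~\ref{main}.

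Every field between $\bC$ and $\bC(X)$ is finitely generated over $\bC$, so it is the function field of a smooth projective variety dominated by $X$. This gives Theorem~\ref{fields}.
\end{proof}

\begin{remark}
The argument for $r<n$ uses only $d\ge\max(r+3,d_0)$. So it also applies to a very general Calabi--Yau hypersurface of degree $d=n+2\ge d_0$: every variety of dimension less than $n$ that it dominates is rationally connected.
\end{remark}

\end{document}
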